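\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\kb}{\overline{k}}
\newcommand{\Vb}{\overline{V}}
\newcommand{\lo}{\mathrm{fx}}
\newcommand{\spe}{\mathrm{sp}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\title{Simple zeros of Artin--Schreier $L$-functions\\ over a fixed finite field}
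\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that almost every $L$-function in the ordinary Artin--Schreier family has only simple zeros. The finite field $\F_q$ is arbitrary and fixed, and the conductor tends to infinity. More precisely, outside a set of density zero, no quotient of two zeros is a root of unity. The proof is $p$-adic: we show that many of the $p$-adic digits of the unit-root Frobenius matrix behave randomly. As a corollary, over any finite field of characteristic two, almost every ordinary hyperelliptic Jacobian has a commutative geometric endomorphism ring.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $k=\F_q$ be a finite field of characteristic $p$, and fix a nontrivial additive character $\psi$ of $\F_p$. Let $\mathcal F_N$ be the set of rational functions $f\in k(t)$ of degree $N$ whose poles on $\mathbb P^1$ are all simple. The curves $y^p-y=f$ with $f\in\mathcal F_N$ are the ordinary Artin--Schreier curves of genus $(p-1)(N-1)$. To such an $f$ we attach the $L$-function
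\[
L(f,s)=\exp\Bigg(\sum_{j\ge1}\frac{s^j}{j}\sum_{\substack{x\in\mathbb P^1(\F_{q^j})\\ f(x)\ne\infty}}\psi\big(\Tr_{\F_{q^j}/\F_p}f(x)\big)\Bigg)=\prod_{i=1}^{2N-2}(1-\alpha_is).
\]
By Weil's theorem the $\alpha_i$ lie on the circle of radius $\sqrt q$. Over $\Q$, the zeros of Dirichlet $L$-functions are conjectured to be simple. The literal analogue is false here: $L(f,s)$ has a repeated factor when $N$ is large and $f$ is invariant under a nonabelian subgroup of $PGL_2(k)$. The random matrix model suggests that such examples are rare. This leads to the following problem: if $q$ is fixed and $N$ grows, are all the zeros of $L(f,s)$ simple for almost every $f$? We prove that they are.

\subsection{Statement of main results}

\begin{theorem}\label{main}
Fix $q$. The proportion of $f\in\mathcal F_N$ for which some quotient $\alpha_i/\alpha_j$ with $i\ne j$ is a root of unity is $O(1/\log\log N)$. In particular, for almost every $f$, all zeros of $L(f,s)$ are simple, and they remain simple over every finite extension of $k$.
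\end{theorem}

\begin{remark}
Much more is known when the genus is fixed and $q$ tends to infinity. For families of curves with large monodromy, Chavdarov \cite{Ch} proved that most zeta numerators are irreducible, and Kowalski \cite{Ko} proved that most have no nontrivial multiplicative relations among their zeros. These estimates are empty when $q$ is fixed and the genus grows.
\end{remark}

\begin{remark}
For fixed $q$, the zeros in the family $\mathcal F_N$ were studied at the mesoscopic scale by Bucur--David--Feigon--Lal\'in \cite{BDFL}, and their one-level density by Entin--Pirani \cite{EP}. Statistics of zeros can give a positive proportion of simple zeros. For instance, Bui--Florea \cite{BF} obtain at least two thirds for quadratic characters in odd characteristic. Even the full pair correlation conjecture would allow every $L$-function in the family to have a multiple zero. In another direction, Koymans--Pagano--Shusterman \cite{KPS} proved density one nonvanishing at the central point for quadratic characters when $q\equiv1\bmod 8$.
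\end{remark}

We know of no earlier result, for any $q$, showing that even a positive proportion of $\mathcal F_N$ has only simple zeros.

\subsubsection{Jacobians of hyperelliptic curves}

When $p=2$, the polynomial $L(f,s)$ is the numerator of the zeta function of $y^2+y=f$. Each ordinary hyperelliptic curve $C/k$ of genus $N-1\ge2$ arises from a number of $f\in\mathcal F_N$ proportional to $1/|\mathrm{Aut}_k(C)|$. Tate's theorem \cite{Ta} therefore gives the following.

\begin{corollary}
Fix a finite field $k$ of characteristic two, and weight curves by $1/|\mathrm{Aut}_k(C)|$. For all but a proportion $O(1/\log\log g)$ of the ordinary hyperelliptic curves $C/k$ of genus $g$, the algebra $\mathrm{End}(\mathrm{Jac}(C)_{\kb})\otimes\Q$ is commutative and is generated by the $q$-Frobenius.
\end{corollary}

\subsection{Outline of proof}

Half of the $\alpha_i$ are $p$-adic units, and it suffices to treat these. They are the eigenvalues of a matrix whose reduction is the permutation action of Frobenius on the poles of $f$ (compare \cite{St}). We sort them by the multiplicative order of their reductions.

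\paragraph{Eigenvalues of large order.} Such an eigenvalue belongs to a single closed point in the polar divisor. In \S\ref{s:deep} we separate these eigenvalues using one further $p$-adic digit of the matrix. This digit is linear in $f$ and is an analogue of the R\'edei matrix.

\paragraph{Eigenvalues of small order.} These are few, but many of them have the same reduction, and a growing number of digits is needed. We vary the residues of $f$ at four closed points. The $d$-th digit then has a $d$-linear leading term. Controlling higher digits through multilinear differences is a central idea in Smith's work on class groups \cite{Sm}. In our situation the matrix has entries in a group ring, so the multilinear forms are the moments of a single measure. We show in \S\ref{s:digits} that if the second moment has large rank, then so do many higher moments.

\paragraph{The second moment.} In \S\ref{s:shallow} we compute the second moment from expansions of differential forms at the branch points. Here we use a $p$-linear operator in place of the $q$-Frobenius, and a lattice that is scaled differently at different branch points. Both devices are used for Newton polygons in \cite{KM}. We then show that the rank is large for most positions of the four closed points.

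\subsection{Further remarks}

We do not prove that $L(f,s)$ is irreducible, and we do not exclude multiplicative relations involving more than two zeros. For odd $p$, we do not compare the zeros of $L(f,s)$ with those of its Galois conjugates. The argument uses ordinarity in an essential way, and it says nothing about eigenvalues of fractional slope in other Artin--Schreier families.

\section{Notation}

\subsection{Conventions}

Implied constants depend only on $q$, and $N$ is large. Let $\cO=\Z_p[\mu_p]$, view $\psi$ as a map to $\cO^\times$, and put $\pi=\psi(1)-1$. We write $\gamma$ for the $q$-power Frobenius of $\kb$, and $\wp(x)=x^p-x$. The symbol $\Tr$ means $\Tr_{k/\F_p}$, and $\tr$ is the trace of a linear map. A closed point of $\mathbb P^1$ is identified with a $\gamma$-orbit $Z$, so that its degree is $|Z|$. For $m$ prime to $p$, let $e(m)$ be the order of $p$ modulo $m$. We set
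\[
m_0=(\log N)^3,\qquad m_1=\exp\big((\log\log N)^3\big),\qquad r=\big\lceil\exp\big((\log N)^{1/3}\big)\big\rceil .
\]

\subsection{Frobenius modules}

Let $S$ be a finite $\gamma$-stable set of points. For a ring $A$, let $A^S_0\subset A^S$ be the vectors with sum zero. We write $P$ for the permutation action of $\gamma$ on $\Z_p^S$ and $\F_p^S$. On $\kb^S$ we let $\gamma$ act by $(\gamma u)_{\gamma x}=u_x^q$. \emph{Equivariant} means compatible with $\gamma$.

Let $W$ be a finite $\F_p[\gamma]$-module. For $v\in W\otimes\kb$, the power $v^p$ is taken in the second factor. A linear map $\rho:W\to\kb$ is extended $\kb$-linearly to $W\otimes\kb$, and so is $\wp\rho=\wp\circ\rho$. Then
\begin{equation}\label{leibniz}
\wp(\rho(v))=(\wp\rho)(v^p)+\rho(\wp v).
\end{equation}
The natural pairing followed by $\Tr$ is perfect on $(W\otimes\kb)^\gamma\times(W^*\otimes\kb)^\gamma$. We call this \emph{trace duality}.

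\begin{lemma}\label{l:trace}
Suppose $\gamma$ acts on $W$ by $P$. Let $w:W\to W\otimes\kb$ be linear, and assume $Y=\gamma w-wP$ maps $W$ to $W$. Then $\tr(YP^{-1})=\Tr(\wp(\tr w))$.
\end{lemma}

\begin{proof}
We have $(\tr w)^q-\tr w=\tr(YP^{-1})\in\F_p$. Hence $\wp(\tr w)\in k$, and its trace telescopes to $(\tr w)^q-\tr w$.
\end{proof}

\section{Global setup}

Adding a constant to $f$ multiplies every $\alpha_i$ by the same root of unity. We may therefore assume that $f=\sum_{x\in S}f_x$, where $S$ is the set of poles, $f_x=b_x/(t-x)$ for finite $x$, and $f_\infty=b_\infty t$. We call $b_x$ the residue at $x$, and we choose $f$ uniformly at random.

\subsection{The poles of a random function}

\begin{lemma}\label{l:degrees}
With probability $1-O(1/\log\log N)$, the closed points of $S$ satisfy the following.
\begin{enumerate}
\item There are at most $(\log N)^2$ of them, and the $p$-part of each degree is at most $m_0$.
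\item No $m>m_0$ divides the degrees of two of them.
\item If $m>m_0$ is prime to $p$ and divides a degree, then $p^{e(m)}>m^{30}$. If also $m>m_1$, then $e(m)>(\log N)^{12}$.
\item Four of them have prime degrees between $\exp(\sqrt{\log N})$ and $\sqrt N$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are $\gg q^{2N}$ functions $f$, and at most $q^N$ have a given denominator. It thus suffices to treat the prime factors of a uniformly random monic polynomial of degree $N$ or $N-1$. The expected number of factors of degree divisible by $m$ is $O(m^{-1}\log N)$. The expected number of pairs of such factors is $O(m^{-2}\log^2N)$. This gives (1) and (2).

By the divisor bound, there are $O(x^{1/5})$ integers $m\le x$ dividing some $p^e-1<x^{30}$. This gives the first part of (3). For the second, put $L=(\log N)^{12}$ and $\eta=1/\log L$. If $e\le L$, then $p^e-1$ has $O(L)$ prime factors $\ell$, so
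\[
\sum_{m\mid p^e-1,\ m>m_1}\frac1m\le m_1^{-\eta}\prod_\ell(1-\ell^{\eta-1})^{-1}\le m_1^{-\eta}L^{O(1)}.
\]
This is smaller than any fixed power of $1/\log N$.

Finally, the number of factors as in (4) has mean $\frac12\log\log N+O(1)$. It is a sum of pairwise independent indicators, so (4) follows from Chebyshev's inequality.
\end{proof}

From now on we condition on a list of degrees satisfying Lemma \ref{l:degrees}, and on whether $\infty\in S$. Each closed point of degree greater than $m_0$ is then uniform among the closed points of its degree, and is independent of the others. Given $S$, the residues at the different closed points are independent, and are uniform among nonzero elements.

\subsection{The unit-root module}

Let $E$ be the $\F_p$-space of all functions $\sum_{x\in S}f_x\in k(t)$, where we now allow $b_x=0$. Then $E=\bigoplus E_Z$, the sum being over the closed points of $S$. Put $G=\Hom(E,\F_p)$ and $\Lambda=\Z_p[G]$. Let $Y\to\mathbb P^1$ be the geometrically connected $G$-cover generated by functions $y_f$, linear in $f\in E$, with
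\[
y_f-y_f^p=f,\qquad g(y_f)=y_f+g(f).
\]
Let $\partial Y$ be the set of geometric points above $S$. Let $H_j$ be the group of functions in $\kb(Y)^\times$ whose orders outside $\partial Y$ are divisible by $p^j$, modulo $p^j$-th powers. For $H=\varprojlim H_j$, Kummer theory gives an exact sequence
\begin{equation}\label{kummer}
0\to T_p\big(\mathrm{Jac}(Y)(\kb)\big)\to H\xrightarrow{\ \ord\ }(\Z_p)^{\partial Y}_0\to0 .
\end{equation}
By Cartier's theorem, $d\log$ identifies $H/p=H_1$ with the forms that are regular outside $\partial Y$ and fixed by the Cartier operator $\mathcal C$. The next lemma is a case of a theorem of Nakajima \cite{Na}.

\begin{lemma}
The $\Lambda$-module $H$ is free of rank $N-1$. Summing orders over each fiber identifies $H\otimes_\Lambda\Z_p$ with $(\Z_p)^S_0$.
\end{lemma}

\begin{proof}
The $G$-invariants of $H_1$ are the logarithmic forms on $\mathbb P^1-S$. They have dimension $N-1$, so $H_1$ embeds in $\F_p[G]^{N-1}$. By \eqref{kummer} and the Deuring--Shafarevich formula (see \cite{Cr}), we have $\dim H_1=|G|(N-1)$. Thus $H_1$, and hence $H$, is free. The map to $(\Z_p)^S_0$ is surjective, and the ranks agree.
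\end{proof}

Each $f\in E$ defines a character $\chi_f(g)=\psi(g(f))$. By the \emph{eigenvalues of $f$} we mean those of $\gamma$ on $H\otimes_{\chi_f}\cO$, listed with multiplicity. Suppose every $b_x$ is nonzero. Then $\chi_f$ does not occur in the last term of \eqref{kummer}, so these eigenvalues are the unit reciprocal roots of $L(\pm f,s)$. The sign is immaterial, as the two polynomials are Galois conjugate. By the functional equation, the other $N-1$ reciprocal roots are $q$ divided by the unit roots of the conjugate polynomial. \emph{It therefore suffices to prove Theorem \ref{main} for the eigenvalues of $f$.}

The \emph{order} of an eigenvalue is the multiplicative order of its reduction. Since
\[
\det\big(T-P\mid(\Z_p)^S_0\big)=\frac1{T-1}\prod_Z\big(T^{|Z|}-1\big),
\]
at most $(\log N)^{11}$ eigenvalues have order $\le m_0$, and at most $m_1^3$ have order $\le m_1$. We call an eigenvalue \emph{shallow} if its order is at most $m_1$, and \emph{deep} otherwise.

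\subsection{Differential forms and residues}\label{ss:forms}

Let $x\in S$ have inertia group $G_x$, and choose a point $\tilde x$ above it. Define a $\Lambda$-linear map
\[
\nu_x:H\to\Z_p[G/G_x],\qquad \nu_x(\varphi)=\sum_{g\in G/G_x}\ord_{\tilde x}(g\varphi)\,[g^{-1}].
\]
Given finitely many $f_i\in E$, write $y_i=y_{f_i}$. Let $R=\F_p[\varepsilon_i]/(\varepsilon_i^2)$, made into a $\Lambda$-algebra by $[g]\mapsto\prod(1+\varepsilon_ig(f_i))$. The operators $\mathcal C$, $\gamma$ and $x\mapsto x^p$ act on the coefficients of the monomials in the $\varepsilon_i$.

\begin{lemma}\label{l:forms}
There is an equivariant $R$-linear map $\varphi\mapsto\omega(\varphi)$ from $H\otimes_\Lambda R$ to the forms on $\mathbb P^1_{\kb}-S$ with coefficients in $R$, with the following properties.
\begin{enumerate}
\item We have $\omega=\mathcal C\big(\prod(1+\varepsilon_if_i)\,\omega\big)$.
\item If at most one $f_i$ has a pole at $x$, then $\omega$ has at most a simple pole there.
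\item If no $f_i$ has a pole at $x$, then $\prod(1+\varepsilon_iy_i(\tilde x))\cdot\Res_x\omega(\varphi)=\nu_x(\varphi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\beta=\prod(1+\varepsilon_iy_i)$ and define $\omega$ by $\beta\omega=\sum_{g\in G}d\log(g\varphi)\otimes[g^{-1}]$. An element $g$ multiplies both $\beta$ and this sum by $[g]$, so $\omega$ descends to $\mathbb P^1$. Since $\beta\omega$ is fixed by $\mathcal C$ and $\beta=\prod(1+\varepsilon_iy_i^p)(1+\varepsilon_if_i)$, we get (1). The Cartier operator lowers every pole order that is at least two. This gives (2), by induction on the monomials in the $\varepsilon_i$. For (3), first sum over $G_x$. This replaces $\varphi$ by its norm to $Y/G_x$, which is unramified above $x$, and does not change the order at $\tilde x$.
\end{proof}

We use superscripts for coefficients: $\omega^1$ is the coefficient of $\varepsilon_1$, $\omega^{12}$ is that of $\varepsilon_1\varepsilon_2$, and $\omega^\emptyset$ is the constant term. We put $\rho_x=\Res_x\omega$, and we write $\omega(x)$ for the value of $\omega/dt$ at $x$. If $\varphi$ reduces to $c\in(\F_p)^S_0$, then
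\[
\omega^\emptyset=\omega_c:=\sum_{x\ne\infty}\frac{c_x\,dt}{t-x}.
\]

\section{Deep eigenvalues}\label{s:deep}

\begin{proposition}\label{p:deep}
With probability $1-O(1/m_0)$, no quotient of a deep eigenvalue by another eigenvalue is a root of unity.
\end{proposition}

\subsection{The first digit}

Choose an isomorphism $(\Z_p)^S_0\otimes\Lambda\cong H$ lifting the identity. After applying $\chi_f$, the matrix of $\gamma$ is congruent to $P+\pi F^1$ modulo $\pi^2$. Here $F^1$ is the coefficient of $\varepsilon_1$ in this matrix when we take $f_1=f$ in \S\ref{ss:forms}. It is linear in $f$. Lemma \ref{l:forms} gives
\[
\gamma\rho^1-\rho^1P=F^1,\qquad \wp\rho^1_x(c)=\Res_x(f\omega_c).
\]

Let $Z\subset S$ be a closed point of degree $h>m_0$, and let $\theta:\Z/h\to\F_p$ have sum zero. Let $C_\theta$ be the endomorphism of $\F_p^S$ that equals $\sum\theta(j)P^j$ on $\F_p^Z$ and is zero on the other coordinates. Put $\tau(\theta)=\tr(C_\theta F^1P^{-1})$. Applying Lemma \ref{l:trace} to $w=C_\theta\rho^1$ gives $\tau(\theta)=\Tr\sum_{x\in Z}\Res_x(f\omega_{C_\theta\mathbf e_x})$, where $\mathbf e_x$ is the standard basis vector. In particular,
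\begin{align}
\tau(\theta)&=\theta(0)\Tr\sum_{x\in Z}f(x)&&\text{if $f$ is regular on $Z$},\label{tau1}\\
\tau(\theta)&=\Tr\sum_{x\in Z}b_x\sum_{j=1}^{h-1}\frac{\theta(j)}{x-x^{q^j}}&&\text{if }\theta(0)=0.\label{tau2}
\end{align}
We extend $\tau$ linearly to $\kb$-valued sequences with sum zero.

\begin{lemma}\label{l:first}
Suppose the values of $\theta:\Z/h\to\kb$ have sum zero and span an $\F_p$-space of dimension $D$. Condition on the closed points other than $Z$ and on their residues. Then $\tau(\theta)$ takes any given value with probability $O(p^{-D/3})$.
\end{lemma}

\begin{proof}
We may assume that $D$ is large. Put $D'=\lceil D/3\rceil$ and $w=D-D'$. Composing $\theta$ with the linear maps $\kb\to\F_p$ gives a $D$-dimensional space of sequences. Choose a $D'$-dimensional subspace $\Theta$ whose members vanish for $-w<j\le0$.

For nonzero $\theta'\in\Theta$, consider the rational function $\sum_{j=1}^{h-w}\theta'(j)/(x-x^{q^j})$. It is nonzero, since it has a pole at any point whose degree is the largest $j$ that occurs. It has at most $2q^{h-w}$ zeros. At least $q^h/2$ elements of $\kb$ have degree $h$. Thus, outside probability $4p^{D'}q^{-w}\ll p^{-D/3}$, none of these functions vanishes on $Z$. In that case \eqref{tau2} shows that a basis of $\Theta$ gives $D'$ independent linear forms in the residue at $Z$. The value of $\tau(\theta)$ determines all of them.
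\end{proof}

\subsection{Separating the eigenvalues}

\begin{proof}[Proof of Proposition \ref{p:deep}]
Let $\zeta$ be the reduction of an eigenvalue of order $m>m_0$, with Teichm\"uller lift $[\zeta]$. Exactly one closed point $Z$ has degree $h$ divisible by $m$. Let $Q$ be the $p$-part of $h$. On the residue disc of $\zeta$, the characteristic polynomial is an invertible power series times
\begin{equation}\label{local}
T^h-1-\pi A(T).
\end{equation}
Here $A$ is a power series in $T-[\zeta]$ over an unramified extension of $\cO$, with reduction $\overline A=(T^h-1)\tr((T-P)^{-1}F^1)$. Modulo $T^h-1$, the matrix $(T^h-1)(T-P)^{-1}$ equals $\sum_jT^{-j}P^{j-1}$ on the coordinates in $Z$, and is zero on the others. Therefore
\[
\overline A(\zeta)=\tau(j\mapsto\zeta^{-j}),\qquad\text{and}\qquad-\zeta\overline A{}'(\zeta)=\tau(j\mapsto j\zeta^{-j})\quad\text{if }Q>1 .
\]
Put $a(\zeta)=\overline A(\zeta)/(h/Q)$. We claim that with probability $1-O(1/m_0)$, the following hold for all such $\zeta$.
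\begin{enumerate}
\item[(a)] $a(\zeta)\notin\F_p$.
\item[(b)] If $Q>1$, then $\overline A{}'(\zeta)\ne0$.
\item[(c)] $a(\zeta)-a(\zeta')\notin\F_p$ whenever $\zeta'\ne\zeta$ is the reduction of an eigenvalue with order in $(m_0,m]$.
\item[(d)] If $m>m_1$, then $a(\zeta)$ has degree greater than $(\log N)^{11}$ over $\F_p$.
\end{enumerate}
By Lemma \ref{l:first}, each instance fails with probability $O(p^{-e(m)/6})$. For (a), (b) and (d) we have $D=e(m)$, and for (d) we also use $e(m)>(\log N)^{12}$. In (c), if $\zeta'$ belongs to another closed point, then $a(\zeta')$ modulo $\F_p$ does not depend on $Z$ or its residue, by \eqref{tau1}. If $\zeta'$ belongs to $Z$, let $L$ be the span of the elements $\zeta^{-j}-\zeta'^{-j}$. Then $L+\zeta'^{-1}L$ contains every $(\zeta^{-1}-\zeta'^{-1})\zeta^{-j}$, so $D\ge e(m)/2$. There are $O(m^3)$ instances for each $m$, and $p^{-e(m)/6}<m^{-5}$. The claim follows.

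Assume (a)--(d). Let $\alpha$ be a deep eigenvalue and let $\alpha'$ be another eigenvalue, of no greater order, with $\alpha'/\alpha$ a root of unity. We use primes for the data of $\alpha'$. Put $x=\alpha/[\zeta]$ and $x'=\alpha'/[\zeta']$, so that $x'=\xi x$ with $\xi\in\mu_{p^\infty}$. By \eqref{local}, the element $(x^Q-1)/\pi$ is integral and reduces to $a(\zeta)$.

Suppose $\alpha'$ has order at most $m_0$. Then it has degree at most $(\log N)^{11}$ over $\Q_p(\mu_p)$. The residue field of $\Q_p(\mu_{p^\infty},\alpha')$ has no larger degree, and it contains $a(\zeta)$. This contradicts (d).

Suppose $\alpha'$ has order greater than $m_0$. Note that a $p$-power root of unity congruent to $1$ modulo $\pi$ lies in $\mu_p$. If $Q>Q'$, then $x'^Q\equiv1\bmod\pi^2$. Hence $\xi^Q\in\mu_p$ and $a(\zeta)\in\F_p$, contradicting (a). The case $Q<Q'$ is symmetric. If $Q=Q'$, then again $\xi^Q\in\mu_p$, so $a(\zeta)-a(\zeta')\in\F_p$. By (c) we get $\zeta=\zeta'$, and it follows that $Q>1$ and $\xi^Q=1$. Then $\alpha^h=\alpha'^h$, so $A(\alpha)=A(\alpha')$, and (b) gives $\alpha=\alpha'$. But by (a), the Weierstrass polynomial of \eqref{local} is Eisenstein, so it has no repeated root.
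\end{proof}

\section{The shallow Frobenius matrix}\label{s:shallow}

\subsection{A lattice of matrices}

Fix four closed points $Z_1,\dots,Z_4$ as in Lemma \ref{l:degrees}(4), selected by their degrees. Let $S_\spe$ be their union and let $S_\lo=S-S_\spe$. We will fix the residues on $S_\lo$ and vary those on the special set $S_\spe$.

Let $E_i'\subset E_{Z_i}$ consist of the $f$ with $\Tr\sum_{z\in Z}f(z)=0$ for every closed point $Z\ne Z_i$ of $S$. For $f\in E_i'$ and $z\in S-Z_i$ we can choose solutions $y_f(z)$ of $y-y^p=f(z)$ that are linear in $f$ and equivariant in $z$. For $z\in S_\lo$, take $\tilde z$ to be a point where the functions $y_f$ have these values. Put $E'=\bigoplus E_i'$ and $G'=\Hom(E',\F_p)$.

Fix $f_0\in E$ with nonzero residues on $S_\lo$. We study the coset $f_0+E'$. The map $g\mapsto(g(f_0),g|_{E'})$ makes $\Lambda_0=\Z_p[\F_p\times G']$ a $\Lambda$-algebra. Let $\delta=[(1,0)]-1$, so that $\Lambda_0/\delta=\Z_p[G']$.

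By Hensel's lemma, each of our $\gamma$-modules splits functorially into a shallow part and a deep part. Let $V$ and $V_\lo$ be the shallow parts of $(\Z_p)^S_0$ and $\Z_p^{S_\lo}$, and let $n\le m_1^3$ be the rank of $V$. Note that $S$ has at most $n+1$ closed points and that $n^3\le r$. The shallow part of $\Z_p^{Z_i}$ consists of the constant vectors. Hence the restriction map $c\mapsto c_\lo$ sends $V$ onto $V_\lo$. Its kernel $V_\spe$ has rank three. A bar will denote reduction to $\F_p$.

The map $\nu=(\nu_z)_{z\in S_\lo}:H\otimes_\Lambda\Z_p[G']\to\Z_p[G']^{S_\lo}$ is equivariant. By Nakayama's lemma it is surjective on shallow parts. We may therefore identify the shallow part of $H\otimes_\Lambda\Lambda_0$ with $V\otimes\Lambda_0$, lifting the identity of $V$, in such a way that $\nu(c)=c_\lo$ modulo $\delta$. The matrix $F$ of $\gamma$ then satisfies
\begin{equation}\label{rows}
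(Fc)_\lo=Pc_\lo+\delta Xc\qquad\text{for some }X\in\Hom(V,V_\lo)\otimes\Lambda_0 .
\end{equation}
Define
\[
V'=\{v\in V\otimes\cO: v_\lo\equiv0\bmod\pi\},\qquad\cL=\Hom_\cO(V\otimes\cO,V').
\]
After setting $\delta=\pi$ we have $F=P+\sum_{g\in G'}F_g[g]$ with $F_g\in\cL$. For $f\in E'$, the shallow eigenvalues of $f_0+f$ are the eigenvalues of
\[
F(f)=P+\sum_g\psi(g(f))F_g .
\]
The map $v\mapsto(v_\lo/\pi,v)\bmod\pi$ identifies $\Vb{}'=V'/\pi V'$ with $\Vb_\lo\oplus\Vb_\spe$. Each $F(f)$ preserves $V'$ and acts on $\Vb{}'$ by $P'(u,c)=(Pu+X^\emptyset c,\,c)$, where $X^\emptyset$ is the reduction of $X$ to $\F_p$.

\begin{definition}
The \emph{$d$-th moment} is the multilinear map on $(E')^d$ given by
\[
M_d(f_1,\dots,f_d)=\sum_gg(f_1)\cdots g(f_d)\,\overline F_g\ \in\ \cL/\pi\cL=\Hom(\Vb,\Vb{}').
\]
A \emph{test} is a linear map $C:\Vb{}'\to\Vb$ with $CP'=PC$. For a test $C$, let $B_C$ be the bilinear form $\tr(CM_2P^{-1})$ on $E'$.
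\end{definition}

\begin{proposition}\label{p:rank}
Outside an event of probability $O(1/\log N)$, which depends only on $S$ and the residues on $S_\lo$, the following holds. There is a test $C_0$, either zero or of rank at least three, such that every test $C$ with $\rank B_C\le r$ is a multiple of $C_0$.
\end{proposition}

The proof occupies the rest of this section.

\subsection{A formula for the second moment}

Let $f_1\in E_1'$ and $f_2\in E_2'$, and apply Lemma \ref{l:forms} to $f_0,f_1,f_2$. Then $\delta$ maps to $\varepsilon_0$, and $M_2(f_1,f_2)=(X^{12},F^{12})$. We obtain forms $\omega(c)$ for $c\in\Vb$. Modulo $\varepsilon_0$ they have simple poles, and
\begin{equation}\label{sources}
\wp\rho_x^i=\Res_x(f_i\omega^\emptyset),\qquad\wp\rho_x^{12}=\sigma_x:=\Res_x\big(f_1\omega^2+f_2\omega^1+f_1f_2\omega^\emptyset\big).
\end{equation}
For $z\in S_\lo$, our normalization of $\nu$ gives $\rho_z^{12}(c)=c_zy_1(z)y_2(z)$ and
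\begin{equation}\label{away}
\rho_z^i(c)=-c_zy_i(z).
\end{equation}

Let $E_i''\subset E_i'$ be the subspace on which $F^i=0$ and \eqref{away} holds for all $z\in S-Z_i$. When $F^i=0$, the map $\rho^i$ is equivariant. The two sides of \eqref{away} then differ by an equivariant map $\Vb\to\F_p^{S-Z_i}$. Hence $E_i''$ has codimension $O(n^2)$ in $E_{Z_i}$.

Put $S^\flat=S-Z_1-Z_2$, and
\[
\omega^\flat(c)=\sum_{z\in S^\flat,\ z\ne\infty}c_z\,y_1(z)y_2(z)\frac{dt}{t-z}.
\]
Let $f_{0,z}$ be the polar part of $f_0$ at $z$. Near $z\in S_\lo$ we expand $y_i$ at the point $\tilde z$. Finally, let $W_{12}\subset\Vb{}'$ be spanned by $\Vb_\lo$ and the line in $\Vb_\spe$ supported on $Z_1\cup Z_2$.

\begin{lemma}\label{l:formula}
To each test $C$ we can attach, linearly in $C$, equivariant data $\ell_z\in\Vb$ $(z\in S_\lo)$, $\lambda_x\in\Vb\otimes\kb$ $(x\in S_\spe)$ and $\kappa\in\Vb\otimes\kb$. They lie in the span of the image of $C$ and have the following properties.
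\begin{enumerate}
\item We have $\wp\lambda_x=f_\ell(x)+\kappa$, where $f_\ell=\sum_z\ell_zf_{0,z}$.
\item The family $\ell$ is determined by $C|_{\Vb_\lo}$. If $\ell=0$, then $\kappa=0$, $\lambda$ vanishes on $Z_1$, and $\lambda$ is a constant $\lambda_2\in\Vb$ on $Z_2$. If moreover $\lambda_2=0$, then $C$ vanishes on $W_{12}$.
\item For $f_1\in E_1''$ and $f_2\in E_2''$,
\begin{equation}\label{formula}
\begin{split}
B_C(f_1,f_2)=\Tr\Big[&\sum_{x\in Z_1\cup Z_2}\sigma_x(\lambda_x^p)-\sum_{z\in S^\flat}\kappa_z\,y_1(z)y_2(z)\\
&+\sum_{z\in S_\lo}\Res_z f_{0,z}\big(\omega^\flat+y_1\omega^2+y_2\omega^1+y_1y_2\omega^\emptyset\big)(\ell_z)\Big].
\end{split}
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Near $z\in S_\lo$, the form $\eta=(1+\varepsilon_1y_1)(1+\varepsilon_2y_2)\omega$ satisfies $\eta=\mathcal C((1+\varepsilon_0f_0)\eta)$. Write $\Res_z\eta(c)=c_z+\varepsilon_0u_z(c)$. Taking residues, and using \eqref{rows} and the equivariance of $\omega$, we find that modulo $\varepsilon_0$
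\begin{equation}\label{u}
\wp u_z=\Res_z(f_0\eta),\qquad\gamma u(c)=Xc+u(Fc).
\end{equation}
Define $\iota:\Vb{}'\to\kb^{S_\lo}\oplus\kb^{S_\spe}$ by $\iota(u,c)=(u+u^\emptyset(c),c)$. It is equivariant by \eqref{u}. For $w=(u^{12},\rho^{12}|_{S_\spe})$, the coefficient of $\varepsilon_1\varepsilon_2$ in \eqref{u} and in $\gamma\rho=\rho F$ gives
\begin{equation}\label{cocycle}
\gamma w-wP=\iota\circ M_2(f_1,f_2).
\end{equation}

Let $K$ be the set of pairs $(u,c)$ with $c\in(\F_p)^{S_\spe}_0$ and $\wp u_z=\Res_z(f_{0,z}\omega_c)$ for all $z\in S_\lo$. It is a $\gamma$-stable $\F_p$-form of $\kb^{S_\lo}\oplus(\kb)^{S_\spe}_0$, and its shallow part is $\iota(\Vb{}')$. Extend $C\iota^{-1}$ by zero on the deep part of $K$, then $\kb$-linearly, and finally by zero on the indicator vector of $Z_1$. The result is an equivariant map
\[
\widehat C(u,\rho)=\sum_z\ell_zu_z+\sum_x\lambda_x\rho_x,
\]
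which takes $K$ into $\Vb$. For finite $x\ne z$ we have
\begin{equation}\label{res}
\Res_z\frac{f_{0,z}\,dt}{t-x}=-f_{0,z}(x).
\end{equation}
Applying $\wp$ to $\widehat C$ on $K$ thus shows that $\wp\lambda_x-f_\ell(x)$ is independent of $x$. This proves (1). If $\ell=0$, then $\widehat C$ kills the vectors with sum zero on each $Z_i$. So $\lambda$ is constant on each $Z_i$, and (2) follows.

By \eqref{cocycle}, Lemma \ref{l:trace} and \eqref{leibniz},
\[
B_C(f_1,f_2)=\Tr\Big[\sum_{z\in S_\lo}\Res_z(f_0\eta^{12})(\ell_z)+\sum_{x\in S_\spe}\rho_x^{12}\big(f_\ell(x)+\kappa\big)+\sum_{x\in S_\spe}\sigma_x(\lambda_x^p)\Big].
\]
The form $\eta^{12}=\omega^{12}+y_1\omega^2+y_2\omega^1+y_1y_2\omega^\emptyset$ is regular at $z$, so we may replace $f_0$ by $f_{0,z}$. By \eqref{res}, the poles of $\omega^{12}$ on $S_\spe$ cancel the terms $\rho_x^{12}(f_\ell(x))$. By the residue theorem, $\sum_{S_\spe}\rho_x^{12}(\kappa)=-\sum_{S_\lo}\kappa_zy_1(z)y_2(z)$.

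It remains to treat $x\in Z_3\cup Z_4$. Put $\rho_x^\flat(c)=c_xy_1(x)y_2(x)$. Then \eqref{away} gives $\sigma_x=\wp\rho_x^\flat$. By \eqref{leibniz} we may replace $\sigma_x(\lambda_x^p)$ by $-\rho_x^\flat(f_\ell(x)+\kappa)$, since the sum changes by an element of $\wp(k)$. This yields \eqref{formula}.
\end{proof}

\subsection{Lower bounds for the rank}

Let $\Vb^{(i)}\subset\Vb$ be the hyperplane of vectors vanishing on $Z_i$. Formula \eqref{formula} involves auxiliary data that depend on $S$ in an uncontrolled way. In the next two lemmas we take a union bound over all possible values of these data. The exceptional events therefore depend only on $S$ and the residues on $S_\lo$.

\begin{lemma}\label{l:II}
With probability $1-O(1/\log N)$, every test $C$ that has image in $\Vb^{(2)}$ and is nonzero on $W_{12}$ satisfies $\rank B_C>2r$.
\end{lemma}

\begin{proof}
Condition on $S-Z_2$ and on the residues on $S_\lo$. Fix a subspace $D\subset E_{Z_1}$ of dimension $4r$. Suppose $C$ is such a test and $\rank B_C\le2r$. We restrict all the forms to $\Vb^{(2)}$, a space that does not depend on $Z_2$. Then $\omega^\emptyset$ and $\omega^1$ are regular on $Z_2$.

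\emph{Step 1: equations for the points of $Z_2$.} The right side of \eqref{formula} depends on $f_2$ through an equivariant triple. It consists of the residues $b_x$ of $f_2$, the maps $\rho_x^2$ for $x\in Z_2$, and the values $y_2(z)$ for $z\notin Z_2$. Here we use \eqref{away} and the relation $dy_2=df_2$. Thus \eqref{formula} defines a linear form $\Theta_{f_1}$ on all equivariant triples, which is linear in $f_1$. Let $\mathcal S$ be the space of equivariant triples satisfying
\begin{equation}\label{triples}
\wp\rho_x^2-b_x\omega^\emptyset(x)=0,\qquad\wp y_2(z)+f_2(z)=0.
\end{equation}
The triples that come from $E_2''$ have codimension $O(n^2)$ in $\mathcal S$. Hence some nonzero $f_1\in D\cap E_1''$ has $\Theta_{f_1}|_{\mathcal S}=0$. By trace duality, there are equivariant $\mu_x\in\Vb^{(2)}\otimes\kb$ and $\tau_z\in\kb$ with
\[
\Theta_{f_1}=\Tr\Big[\sum_{x\in Z_2}\big(\wp\rho_x^2-b_x\omega^\emptyset(x)\big)(\mu_x^p)+\sum_{z\notin Z_2}\tau_z\big(\wp y_2(z)+f_2(z)\big)\Big].
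\]
On the other hand, for $x\in Z_2$ we have $\sigma_x=f_1(x)\rho_x^2+b_x(\omega^1+f_1\omega^\emptyset)(x)$. In every other term of \eqref{formula}, the coefficients of $b_x$ and $\rho_x^2$ are rational functions of $x$. Comparing coefficients, we find that for $x\in Z_2$ the pair $(\lambda,\mu)=(\lambda_x,\mu_x)$ satisfies
\begin{gather}
\wp\lambda=f_\ell(x)+\kappa,\qquad\mu-\mu^p=f_1(x)\lambda^p+A_1(x),\label{cover}\\
\Psi:=\big((\omega^1+f_1\omega^\emptyset)(\lambda^p)+\omega^\emptyset(\mu^p)\big)(x)+A_2(x)=0.\notag
\end{gather}
Here $A_1$ and $A_2$ are rational functions with poles of bounded order in $S-Z_2$.

\emph{Step 2: counting systems.} These equations are determined by $f_1$, $\ell$, $\kappa$, the restrictions of $\lambda$ and $\rho^1$ to $Z_1$, the values of $y_1$ on $S^\flat$, and $\tau$. There are $p^{4r+O(n^2)}$ choices for the first three. Each of the others is an equivariant solution of an Artin--Schreier equation determined by the preceding data, and so has at most $p^{n+1}$ values. (For $\tau$, this equation comes from the coefficient of $y_2(z)$.) The system therefore lies in a list of size $p^{O(r)}$ that does not depend on $Z_2$.

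\emph{Step 3: counting solutions.} Equations \eqref{cover} define a cover of the $x$-line of degree at most $p^{2n}$. We claim that $\Psi$ does not vanish identically on any component that can contain our solution. Let $y$ satisfy $y-y^p=f_1$. Since $f_1$ has a simple pole, $y^p\notin\kb(x)$.

If $\ell=0$, we need only the components on which $\lambda=\lambda_2\ne0$. In this case \eqref{formula} reduces to its terms on $Z_2$, so $A_1=0$. Then $\mu-y\lambda_2$ is constant, and $\Psi$ is $y^p\omega_{\lambda_2}(x)$ plus a rational function. This is nonzero.

If $\ell\ne0$, then $f_\ell$ has a simple pole. On any component, some Galois automorphism therefore sends $\lambda$ to $\lambda+c$, with $0\ne c\in\Vb^{(2)}$. It sends $\mu$ to $\mu+yc$ plus a constant. Hence it changes $\Psi$ by $y^p\omega_c(x)$ plus a rational function, and again $\Psi\ne0$.

The function $\Psi$ has $O(p^{2n}N)$ poles. So each system allows $O(p^{2n}N)$ values of $x$, and the probability in question is at most $p^{O(r)}Nq^{-|Z_2|}$. This suffices, as $|Z_2|\ge\exp(\sqrt{\log N})$.
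\end{proof}

\begin{lemma}\label{l:I}
With probability $1-O(1/\log N)$, every test $C$ with $C(W_{12})\not\subset\Vb^{(3)}$ satisfies $\rank B_C>2r$.
\end{lemma}

\begin{proof}
Condition on $S-Z_3$ and on the residues on $S_\lo$. Fix subspaces of $E_{Z_1}$ and $E_{Z_2}$ of dimension $103r$. If $\rank B_C\le2r$, they contain subspaces $D_1\subset E_1''$ and $D_2\subset E_2''$ of dimension $100r$ with $B_C(D_1,D_2)=0$.

\emph{Step 1: dependence on $Z_3$.} Let $c\in\Vb_\spe$ be supported on $Z_3\cup Z_4$ and equal to $1$ on $Z_3$. Then $\Vb=\Vb^{(3)}\oplus\F_pc$, and $C$ splits accordingly as a sum of two tests. For the first test, \eqref{formula} does not involve the points of $Z_3$. The second is nonzero on $W_{12}$, and we write its data as $\ell_zc$, $\lambda_xc$ and $\kappa c$ with scalars $\ell_z$, $\lambda_x$, $\kappa$.

The forms $\omega^\emptyset(c)$, $\omega^i(c)$ and $\omega^\flat(c)$ have residues $1$, $-y_i(z)$ and $y_1(z)y_2(z)$ at $z\in Z_3$. The only other dependence on $Z_3$ is through $\rho^i(c)|_{Z_i}$. Fix an $\F_p$-linear endomorphism of $(\kb^{Z_i})^\gamma$ that is a right inverse to $\wp$ on the image of $\wp$. By \eqref{sources}, $\rho^i(c)|_{Z_i}$ is its value on $(\Res_xf_i\omega_c)_x$, plus a constant in $\F_p$ that is linear in $f_i$. By trace duality, any linear form in $(\sum_{z\in Z_3}1/(x-z))_{x\in Z_i}$ equals $\Tr\sum_{z\in Z_3}A(z)$ for some $A\in k(t)$ with simple poles on $Z_i$. On $D_1\times D_2$ we therefore have
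\[
B_C(f_1,f_2)=\Theta(f_1,f_2)+\Tr\sum_{z\in Z_3}\Phi_{f_1,f_2}\big(z,y_1(z),y_2(z)\big),
\]
where $\Theta$ and $\Phi$ are bilinear in $(f_1,f_2)$, and
\[
\Phi_{f_1,f_2}=-(f_\ell+\kappa)y_1y_2+A_1y_1+A_2y_2+A_0 .
\]
The functions $A_j\in k(t)$ have at most simple poles, all in $S-Z_3$. If $\ell=0$, the formula reduces to $\Phi=\lambda_2f_2y_1+A_0$, with $\lambda_2\in\F_p^\times$.

There are at most $p^{618r^2}$ choices for $(D_1,D_2)$. There are $p^{O(n^2)}$ choices for the data of $C$ that occur in \eqref{formula}. There are $p^{O(rn)}$ linear choices for the values of $y_i$ away from $Z_3$, and for the constants of integration in $\rho^i|_{Z_i}$. Thus $(D_1,D_2,\Theta,\Phi)$ lies in a list of size at most $p^{700r^2}$ that does not depend on $Z_3$.

\emph{Step 2: nontriviality.} Fix a member of the list, and bases $f_{1i}$ and $f_{2j}$ of $D_1$ and $D_2$. Let $Y_D$ be the cover of degree $p^{200r}$ generated by the corresponding functions $y_{1i}$ and $y_{2j}$. We claim that if $(a_{ij})$ is a nonzero matrix over $\F_p$, then $\Phi_a=\sum a_{ij}\Phi_{f_{1i},f_{2j}}$ is not in $\wp(\kb(Y_D))$. Choose $a_{ij}\ne0$. Let $\Delta_1$ and $\Delta_2$ be the commuting difference operators given by $y_{1i}\mapsto y_{1i}+1$ and $y_{2j}\mapsto y_{2j}+1$.

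If $\ell_z\ne0$ for some $z$, then $\Delta_1\Delta_2\Phi_a=-a_{ij}(f_\ell+\kappa)$ has a pole at $z$. The cover is unramified there, so $\Phi_a$ has a simple pole above $z$. This proves the claim in this case.

If $\ell=0$, suppose $\Phi_a=\wp w$. Then $\Delta_2w$ is constant, while $\Delta_1w+\lambda_2\sum_{j'}a_{ij'}y_{2j'}$ is constant. Hence $0=\Delta_1\Delta_2w=-\lambda_2a_{ij}$, a contradiction.

\emph{Step 3: counting points.} Put $h=|Z_3|$. Each $z\in Z_3$, with its values $y_f(z)$, is an $\F_{q^h}$-point of $Y_D$ at which the $10^4r^2$ functions $\Phi_{f_{1i},f_{2j}}$ have prescribed traces. The genus of $Y_D$ and the degrees of these functions are $O(p^{200r}N)$. By Step 2 and Weil's bound for additive character sums on curves (see \cite{Bo}), the number of such points is at most
\[
p^{200r-10^4r^2}q^h+O\big(p^{200r}Nq^{h/2}\big).
\]
Multiply by $p^{700r^2}$ and divide by $q^h/2$. Since $h\ge\exp(\sqrt{\log N})$, the result is $O(1/\log N)$.
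\end{proof}

\begin{proof}[Proof of Proposition \ref{p:rank}]
Assume Lemmas \ref{l:II} and \ref{l:I} hold for every ordering of $Z_1,\dots,Z_4$. Let $C$ be a test with $\rank B_C\le2r$. By Lemma \ref{l:I}, the value of $C(u,c)$ on $Z_i$ is zero whenever $c$ vanishes on $Z_i$. It therefore equals $a_i$ times the value of $c$ on $Z_i$, for some $a_i\in\F_p$. If $a_i=0$, then Lemma \ref{l:II} shows that $C$ vanishes on $W_{ji}$ for all $j\ne i$. These spaces span $\Vb{}'$, so $C=0$.

Thus a nonzero $C$ has all $a_i\ne0$. It is then injective on $\Vb_\spe$, so it has rank at least three. Given two tests with $\rank B_C\le r$, some nontrivial combination of them has $a_1=0$ and $\rank B_C\le2r$. That combination is zero, so the two tests are proportional.
\end{proof}

\section{Tensors and \texorpdfstring{$p$}{p}-adic digits}\label{s:digits}

\subsection{Higher moments}

In this section character sums are complex numbers. The \emph{bias} of a multilinear form $T$ over $\F_p$ is the mean value of $\psi(T)$. It equals the probability that $T(f_1,\dots,f_{d-1},\cdot)$ is zero. Lovett \cite{Lo} proved that
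\begin{equation}\label{lovett}
\bias(T+T')\ge\bias(T)\bias(T').
\end{equation}
The next proof uses the geometric rank of \cite{KMZ}. It passes from geometric rank to bias through a field extension, as in \cite{CY}.

\begin{lemma}\label{l:moments}
Let $T_d(f_1,\dots,f_d)=\sum_{g\in G'}a_g\,g(f_1)\cdots g(f_d)$ with $a_g\in\F_p$, and assume $\rank T_2\ge r$. If $d\ge2$ and $d\equiv2\bmod{(p-1)}$, then $\bias(T_d)\le2^{-r/d^d}$.
\end{lemma}

\begin{proof}
Let $X_d\subset(E'\otimes\kb)^{d-1}$ be the cone on which $T_d(f_1,\dots,f_{d-1},\cdot)=0$. If $d>2$ and the first $p$ arguments all equal $f$, then $T_d(f,\dots,f,\dots)=T_{d-p+1}(f^p,\dots)$. Here the power is taken in the factor $\kb$. So a linear section of $X_d$ is a Frobenius preimage of $X_{d-p+1}$. Every component of $X_d$ contains the origin, and hence $\operatorname{codim}X_d\ge\operatorname{codim}X_{d-p+1}$. By induction, $\operatorname{codim}X_d\ge r$.

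It follows that $X_d$ lies in a complete intersection of $r$ forms of degree $d-1$. By B\'ezout's theorem, it contains a proportion at most $((d-1)/p^d)^r\le2^{-r}$ of the points over $\F_{p^d}$. This proportion is the bias of the $\F_p$-multilinear form $\Tr_{\F_{p^d}/\F_p}\circ T_d$ on $E'\otimes\F_{p^d}$. Expanding in a basis of $\F_{p^d}$ writes that form as a sum of $d^d$ forms, each a multiple of $T_d$ in some of the coordinates. By \eqref{lovett} we get $\bias(T_d)^{d^d}\le2^{-r}$.
\end{proof}

\subsection{Equidistribution of digits}

Assume the conclusion of Proposition \ref{p:rank}, and let
\[
\mathcal H=\{Y\in\cL/\pi\cL:\tr(C_0YP^{-1})=0\}.
\]
The lattice $\cL$ is closed under multiplication, so $1+\pi\cL$ is a compact group. Choose $f\in E'$ and $\Gamma\in1+\pi\cL$ independently and uniformly. Put $F^*=\Gamma F(f)\Gamma^{-1}$. It lies in $F(0)+\pi\cL$, and it has the same eigenvalues as $F(f)$.

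\begin{lemma}\label{l:digit}
Let $d\ge2$ with $d\equiv2\bmod{(p-1)}$. The law of $F^*$ modulo $\pi^{d+1}\cL$ is within total variation distance $p^{dn^2}2^{-r/(2d)^d}$ of its average over translations by $\pi^d\mathcal H$.
\end{lemma}

\begin{proof}
The group $\pi\cL/\pi^{d+1}\cL$ has order $p^{dn^2}$. It suffices to bound the mean of $\Xi(F^*-F(0))$ by $2^{-r/(2d)^d}$, for each character $\Xi$ that is nontrivial on $\pi^d\mathcal H$. We have $\Xi(\pi^dY)=\psi(\tr(CYP^{-1}))$ for some linear map $C:\Vb{}'\to\Vb$ that is not a multiple of $C_0$.

Conjugation by $1+\pi^dY$ preserves the law of $F^*$. It adds $\pi^d(YP-P'Y)$ modulo $\pi^{d+1}\cL$. If $C$ is not a test, then $\Xi$ is nontrivial on some such element, and the mean is zero.

If $C$ is a test, then $\rank B_C>r$. Fix $\Gamma$. The $d$-fold difference of $f\mapsto\Gamma F(f)\Gamma^{-1}$ in the directions $f_1,\dots,f_d$ is congruent to $\pi^dM_d(f_1,\dots,f_d)$ modulo $\pi^{d+1}\cL$. Apply the Cauchy--Schwarz inequality $d$ times. The absolute value of the mean over $f$, raised to the power $2^d$, is at most the bias of $\tr(CM_dP^{-1})$. Now use Lemma \ref{l:moments}.
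\end{proof}

\section{Finishing the proof of Theorem \ref{main}}

\subsection{Discriminants}

For a root of unity $\xi$ and an $n\times n$ matrix $A$ with eigenvalues $\alpha_1,\dots,\alpha_n$, put
\[
\Delta_\xi(A)=\prod_{i\ne j}(\alpha_i-\xi\alpha_j).
\]
This is a nonzero polynomial of degree less than $n^2$ in the entries of $A$. Let $A\in F(0)+\pi\cL$ and $d\ge1$. Divide the polynomial $Y\mapsto\Delta_\xi(A+\pi^dY)$ on $\cL$ by a coefficient of least valuation, and let $\overline\Delta_{A,d}$ be its reduction. Its degree $\deg_d(A)$ depends only on $A$ modulo $\pi^d\cL$. If $\Delta_\xi(A)=0$, then $\deg_d(A)\ge1$. Taylor expansion at $Y$ gives
\begin{equation}\label{mult}
\deg_{d+1}(A+\pi^dY)\le\operatorname{mult}_{\overline Y}\overline\Delta_{A,d}\le\deg_d(A).
\end{equation}

\begin{lemma}\label{l:hyperplane}
The restriction of $\overline\Delta_{A,d}$ to any translate of $\mathcal H$ is a nonzero polynomial.
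\end{lemma}

\begin{proof}
We may assume $C_0\ne0$. If the lemma fails, a translate of $\mathcal H\otimes\kb$ is a component of the zero locus of $\overline\Delta_{A,d}$. Choose a point of it that lies on no other component. After extending $\cO$, lift this point to a $Y$ with $\Delta_\xi(A')=0$, where $A'=A+\pi^dY$. (To do so, restrict to a general line and use Weierstrass preparation.)

If $\xi=1$, then $A'$ has a repeated eigenvalue. This is equivalent to the existence of right and left eigenvectors $v$ and $w$ for the same eigenvalue with $w(v)=0$. Let $\mathcal M\subset\cL$ consist of the maps that kill $v$ and have image in $\ker w$. If $\xi\ne1$, let $\mathcal M$ consist of the maps that kill two fixed eigenvectors whose eigenvalues have quotient $\xi$. In both cases $\Delta_\xi$ vanishes on $A'+\pi^d\mathcal M$.

It follows that $\overline Y+\overline{\mathcal M}$ lies in the zero locus, and hence in our component. So $\tr(P^{-1}C_0Y')=0$ for all $Y'\in\overline{\mathcal M}$. In the first case, $P^{-1}C_0$ maps a hyperplane into a line. In the second, its image lies in a plane. Either way $\rank C_0\le2$, contradicting Proposition \ref{p:rank}.
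\end{proof}

\begin{proposition}\label{p:shallow}
For each $\xi$, the probability that $\Delta_\xi(F^*)=0$ is $O(m_1^{-12})$.
\end{proposition}

\begin{proof}
We use the Schwartz--Zippel lemma with multiplicities \cite{DKSS}. It states that a nonzero polynomial of degree $D$ over $\kb$ has mean multiplicity at most $D/p$ on the points with coordinates in $\F_p$. Restricting a polynomial to an affine subspace cannot lower a multiplicity. So \eqref{mult} and Lemmas \ref{l:digit} and \ref{l:hyperplane} give, for $d\ge2$ with $d\equiv2\bmod{(p-1)}$,
\[
\mathbb E\deg_{d+1}(F^*)\le\frac1p\,\mathbb E\deg_d(F^*)+n^2p^{dn^2}2^{-r/(2d)^d}.
\]
For every other $d$, the degree does not increase.

Apply this inequality to the first $K=\lceil18\log_pm_1\rceil$ admissible values of $d$. They are $O((\log\log N)^3)$. Thus $(2d)^d$ and $dn^2$ are $r^{o(1)}$, and the error terms are $O(2^{-\sqrt r})$. The final expected degree is $O(n^2p^{-K}+2^{-\sqrt r})=O(m_1^{-12})$. This bounds the probability in question.
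\end{proof}

\subsection{Finishing the proof}

Suppose the quotient of two shallow eigenvalues is a root of unity $\xi$. The prime-to-$p$ part of its order is at most $m_1^2$. The $p$-part is at most $pn^2$, since $\xi$ has degree at most $n^2$ over $\Q_p(\mu_p)$. This leaves $O(m_1^{10})$ possibilities for $\xi$.

Fix $S$ and the residues on $S_\lo$, outside the exceptional event of Proposition \ref{p:rank}. By Proposition \ref{p:shallow}, such a quotient occurs for a proportion $O(m_1^{-2})$ of each coset $f_0+E'$. These cosets partition the choices of residues on $S_\spe$. Discarding the choices with a zero residue changes the proportion by a bounded factor.

Quotients that involve a deep eigenvalue are excluded by Proposition \ref{p:deep}. The exceptional events in Lemma \ref{l:degrees} and Propositions \ref{p:deep} and \ref{p:rank} have total probability $O(1/\log\log N)$. Theorem \ref{main} follows. \qed

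\end{document}
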